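\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem 2.10}
\newtheorem*{thmB}{Theorem 3.3}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\card}{card}
\newcommand{\AZ}{\mathrm{AZ}}
\newcommand{\covM}{\operatorname{cov}(\mathcal M)}
\newcommand{\dd}{\mathfrak d}
\newcommand{\pp}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\cat}{{}^\frown}

\begin{document}

\title[Summands of sums of uniform injective modules]{Matlis' problem over commutative rings, and the undecidability of the Crawley--J\'onsson--Warfield theorem at $\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

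\begin{abstract}
Let $\AZ(\kappa)$ assert that every direct summand of a direct sum of $\kappa$-generated modules with local endomorphism rings is a direct sum of modules with local endomorphism rings. The Crawley--J\'onsson--Warfield theorem is $\AZ(\aleph_0)$. We prove $\AZ(\kappa)$ for all $\kappa<\covM$, over any ring and for any number of summands. In the opposite direction, we construct in ZFC a commutative local ring $R$ and a countable direct sum of injective hulls $E(R/\PP)$, with each $R_\PP$ noetherian, having a summand which is not a direct sum of indecomposable modules. So Matlis' problem has a negative answer even for commutative rings. The example has size $\dd$, and this is optimal for countable sums. It follows that $\AZ(\aleph_1)$ is independent of ZFC.
\end{abstract}

\maketitle

Indecomposable injective modules, that is, the injective hulls of uniform modules, are the basic pieces in the decomposition theory of injective modules, and they are points of the Ziegler spectrum. Using Eklof's $\Gamma$-invariant, Shelah and Trlifaj \cite{ST} showed that a single such piece can carry any prescribed stationary set. This does not happen over commutative rings, where the invariant takes only one value in each uncountable dimension \cite[Theorem 1.4(i)]{ST}.

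A structure theory built on these pieces must also control their direct sums. The pieces have local endomorphism rings, so uniqueness of decompositions is provided by Azumaya's theorem. Existence of decompositions for direct summands leads to two classical problems:

\smallskip
(1) (Matlis \cite{M}, 1958) Is every direct summand of a direct sum of indecomposable injective modules again such a direct sum?

\smallskip
(2) For which infinite cardinals $\kappa$ is every direct summand of a direct sum of $\kappa$-generated modules with local endomorphism rings a direct sum of modules with local endomorphism rings?

\smallskip
We denote the assertion in (2) by $\AZ(\kappa)$.

The answer to (1) is positive over right noetherian rings \cite{M}, and more generally over rings with the ascending chain condition on essential right ideals \cite{Y}. For further partial answers see \cite{FW}. The theorem of Crawley, J\'onsson and Warfield \cite{CJ}, \cite{W}, \cite[Theorem 26.5]{AF} is $\AZ(\aleph_0)$. Versions of it were obtained for contramodules in \cite{PS} and for additive categories in \cite{BR}. Whether countability can be dropped is recorded as an open problem in \cite[\S 26]{AF} and \cite[\S 11]{PS}.

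We answer (1) in the negative for commutative rings, using only modules of the kind that Matlis classified:

\begin{thmA}
Let $F$ be a field. There are a commutative local $F$-algebra $R$ and a countable family $(\PP_v)$ of prime ideals of $R$ such that each $R_{\PP_v}$ is noetherian, and $\bigoplus_v E(R/\PP_v)^2$ has a direct summand which is not a direct sum of indecomposable modules. The ring $R$ and the modules $E(R/\PP_v)$ have cardinality at most $\max(\dd,\card F)$.
\end{thmA}

Here $\dd$ is the dominating number. The size of the example is no accident, because the Crawley--J\'onsson--Warfield theorem extends up to the covering number of the meager ideal:

\begin{thmB}
$\AZ(\kappa)$ holds for every infinite cardinal $\kappa<\covM$.
\end{thmB}

Both theorems are proved in ZFC. Together they show that $\AZ(\aleph_1)$ is false under CH and true under $\mathrm{MA}+\neg\mathrm{CH}$. The same holds for problem (1) restricted to $\aleph_1$-generated modules over commutative rings.

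Section 1 collects the known results that we use. The commutative example is constructed in Section 2. In Section 3 we prove Theorem 3.3, and show that for countable sums the bound $\covM$ can be replaced by $\dd$. Section 4 contains the independence result and the consequences for Ziegler spectra.

\section{Azumaya modules}

Rings are associative with unit, modules are right modules, and homomorphisms are written on the left. A module is \emph{$\kappa$-generated} if it has a generating set of cardinality at most $\kappa$.

\begin{definition}
A module $M=\bigoplus_{i\in I}M_i$ is an \emph{Azumaya module} if each $\End(M_i)$ is local. For $A\subseteq I$, let $M_A=\bigoplus_{i\in A}M_i$, and let $\pi_A\in\End(M)$ be the projection onto $M_A$. The \emph{support} of $x\in M$ is the finite set of all $i$ with $\pi_ix\ne0$. The elements of $\bigcup_iM_i$ are called \emph{homogeneous}.

A homomorphism $f\colon M\to M'=\bigoplus_kM'_k$ of Azumaya modules has components $f_{ki}\colon M_i\to M'_k$. We write $f\in J$ if no component of $f$ is an isomorphism, and $f\equiv f'$ if $f-f'\in J$.
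\end{definition}

\begin{theorem}\label{known}
Let $M=\bigoplus_{i\in I}M_i$ be an Azumaya module.

(i) Each indecomposable summand of $M$ is isomorphic to some $M_i$.

(ii) If $\kappa$ is infinite and each $M_i$ is $\kappa$-generated, then each summand of $M$ is a direct sum of $\kappa$-generated modules.

(iii) If $I$ is finite, then each summand of $M$ is an Azumaya module. Moreover, whenever $M$ is a summand of $L\oplus L'$, there are $L_1\subseteq L$ and $L_1'\subseteq L'$ with $L\oplus L'=M\oplus L_1\oplus L_1'$.
\end{theorem}

\begin{proof}
(i) is due to Azumaya \cite[Theorem 12.6]{AF}, and (ii) to Kaplansky and Walker \cite[Theorem 26.1]{AF}. For (iii), see \cite[Chapter 2]{F}.
\end{proof}

The next lemma is due to Harada and Sai \cite{HS}. We recall its proof.

\begin{lemma}\label{HS}
$J$ is an ideal in the category of Azumaya modules. For each idempotent $e\in\End(M)$ there are $P\subseteq I$, $a\colon M_P\to M$ and $b\colon M\to M_P$ such that $ba\equiv1$ and $ab\equiv e$.
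\end{lemma}

\begin{proof}
Non-isomorphisms between modules with local endomorphism rings are closed under sums, and under composition with arbitrary maps between such modules. Let $f\colon M\to M'$ and $g\colon M'\to M''$. Take $0\ne x\in M_i$, and let $B$ be the support of $fx$. Then $f_{ki}$ can be an isomorphism only for $k\in B$. Also, $(gf)_{li}$ differs from $\sum_{k\in B}g_{lk}f_{ki}$ by a map which kills $x$, hence by a non-isomorphism.

So $J$ is an ideal. Modulo $J$, homomorphisms compose as column-finite matrices over the residue skew fields of the rings $\End(M_i)$, with one block for each isomorphism type. All such matrices lift to homomorphisms. It remains to factor each block of $e$ through its image.
\end{proof}

\begin{lemma}\label{normal}
Let $N$ be a summand of an Azumaya module $M$. For some $P\subseteq I$, $N$ is isomorphic to the image of an idempotent endomorphism of $M\oplus M_P$ which is congruent modulo $J$ to the projection onto the second summand.
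\end{lemma}

\begin{proof}
Let $N=eM$ with $e^2=e$, and take $P,a,b$ from Lemma \ref{HS}. As in Whitehead's lemma, consider the automorphism
$$g=\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-b&1\end{pmatrix}\begin{pmatrix}1&a\\0&1\end{pmatrix}\equiv\begin{pmatrix}1-e&a\\-b&0\end{pmatrix}.$$
Since $ea\equiv a$, we have $g^{-1}(e\oplus0)g\equiv0\oplus1$.
\end{proof}

The cardinal $\dd$ is the least size of a family $\mathcal H\subseteq\omega^\omega$ such that each function in $\omega^\omega$ is pointwise below a member of $\mathcal H$. The cardinal $\covM$ is the least number of meager sets covering the real line. We have $\aleph_1\le\covM\le\dd\le2^{\aleph_0}$, and Martin's axiom implies $\covM=2^{\aleph_0}$; see \cite{Bl}. We denote by $[H]^\omega$ the set of all infinite subsets of $H$.

\begin{theorem}\label{sets}
(i) \cite[\S7]{Bl} Given fewer than $\covM$ dense subsets of a non-empty countable preordered set, there is a downward directed subset meeting all of them.

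(ii) \cite{GP} For each Borel set $\mathcal X\subseteq[\omega]^\omega$ there is $H\in[\omega]^\omega$ such that $[H]^\omega$ is either contained in $\mathcal X$ or disjoint from it.
\end{theorem}

\section{A counterexample over a commutative ring}

We first construct a domain $S$, a direct sum $L$ of indecomposable injective $S$-modules, and an endomorphism $t$ of $L$ made of residue maps. Then we pass to a square-zero extension $R$ of $S$, chosen so that $t^2$ and $t^3$ extend to the corresponding sum of injective $R$-modules. The summand will come from Schanuel's non-free projective module over $F[t^2,t^3]$ (cf.\ \cite{Ba}).

\medskip
Fix a field $F$. Let $T$ be the tree of finite sequences of natural numbers, ordered by $\subseteq$, and let $V$ be the set of sequences of even length. The symbol $\subset$ denotes proper inclusion. For $v\subset w$ in $V$, let $c(v,w)$ be the initial segment of $w$ of length $|v|+1$. Let $X$ be the set of variables
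$$z_c\quad(c\in T\setminus V),\qquad\qquad y_{vw}\quad(v,w\in V,\ v\subset w).$$
Put $m_{vw}=z_{c(v,w)}\,y_{vw}$. For $w\in V$, define the finite set
$$\sigma_w=\{z_c\mid c\subset w\}\cup\{y_{vv'}\mid v\subset v'\subseteq w\}.$$
Then $\sigma_v\subseteq\sigma_w$ iff $v\subseteq w$. Both variables of $m_{vw}$ belong to $\sigma_w\setminus\sigma_v$.

\begin{definition}
A set $D\subseteq X$ is \emph{admissible} if for each $v\in V$:

(A1) there are only finitely many $k$ such that $z_c\in D$ for some $c\supseteq v\cat k$;

(A2) for each $k$, there are only finitely many $w\supseteq v\cat k$ with $y_{vw}\in D$.
\end{definition}

The admissible sets form an ideal containing the finite sets. This ideal has a cofinal subset $\mathcal D$ of size at most $\dd$. Indeed, fix an injection $\#\colon T\to\omega$. For $h\colon T\to\omega$, let $D_h$ consist of all $z_c$ such that $c(i)\le h(c{\restriction}i)$ for each even $i<|c|$, and of all $y_{vw}$ such that $\#w\le h(c(v,w))$. The sets $D_h$ are admissible and increase with $h$, and each admissible set is contained in one of them. So it suffices to let $h$ run over a dominating family.

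Let $G$ be the subgroup of $\mathbb Z^X$ generated by the characteristic functions of the finite sets and of the members of $\mathcal D$. Let $S$ be the monoid algebra of $G\cap\omega^X$ over $F$. We write elements of this monoid as monomials, which may involve infinitely many variables. Then $S$ is a domain of cardinality at most $\max(\dd,\card F)$. The variables involved in any one element of $S$ form an admissible set.

For a finite $\sigma\subseteq X$, let $S_\sigma$ be the subalgebra spanned by the monomials involving no variable from $\sigma$. Let $K_\sigma$ be its quotient field, viewed inside the quotient field of $S$. Then $S$ is the polynomial ring $S_\sigma[\sigma]$. The ideal $\pp_\sigma$ generated by $\sigma$ is prime, and $S_{\pp_\sigma}=K_\sigma[\sigma]_{(\sigma)}$ is noetherian. The injective hull of $S/\pp_\sigma$ is the module of inverse polynomials \cite{N},
$$E_\sigma=K_\sigma\otimes_FF[\sigma^{-1}].$$
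Here $F[\sigma^{-1}]$ is spanned by the monomials in $\sigma$ with non-positive exponents, and a product having a positive exponent is read as zero. The variables in $\sigma$ act on $E_\sigma$ locally nilpotently, and the elements of $S\setminus\pp_\sigma$ act bijectively. We identify $K_\sigma$ with $K_\sigma\otimes1$, which is the submodule annihilated by $\sigma$.

For $v\in V$ we write $K_v,\pp_v,E_v$ in place of $K_{\sigma_v},\pp_{\sigma_v},E_{\sigma_v}$. Put
$$L=\bigoplus_{v\in V}E_v.$$
A subset of $L$ is \emph{bounded} if it is contained in a finite subsum. The components of $\varphi\in\End_S(L)$ are denoted by $\varphi_{wv}\colon E_v\to E_w$. A variable in $\sigma_v\setminus\sigma_w$ is locally nilpotent on $E_v$ and bijective on $E_w$, so
\begin{equation}\tag{$*$}
\varphi_{wv}=0\quad\text{unless }v\subseteq w.
\end{equation}
For $v\subseteq w$, the map $\varphi_{wv}$ is linear over $S_{\pp_w}$, and in particular over $K_w$.

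Let $\zeta\in X\setminus\sigma$ and $\tau=\sigma\cup\{\zeta\}$. Laurent expansion gives a $K_\tau[\zeta]$-linear map
$$K_\sigma=K_\tau(\zeta)\longrightarrow K_\tau((\zeta))/\zeta K_\tau[[\zeta]]=K_\tau[\zeta^{-1}].$$
Tensoring with $F[\sigma^{-1}]$, we get an $S$-linear map $\partial_\zeta\colon E_\sigma\to E_\tau$ with $\partial_\zeta1=1$. For $v\subset w$, let $\partial_{wv}\colon E_v\to E_w$ be the composite of the maps $\partial_\zeta$, $\zeta\in\sigma_w\setminus\sigma_v$, in some fixed order. Define
$$t_{wv}(x)=\partial_{wv}(m_{vw}x)\qquad(x\in E_v).$$

For any $D\subseteq X$, let $E_\sigma(D)$ be the $S$-submodule of $E_\sigma$ consisting of the inverse polynomials whose coefficients have the form $a/a'$, where $a,a'\in S_\sigma$ and $a'$ involves only variables from $D$. Each finite subset of $E_\sigma$ lies in $E_\sigma(D)$ for some admissible $D$.

\begin{lemma}\label{t}
Let $v\subset w$ and $D\subseteq X$. Then $t_{wv}E_v(D)\subseteq E_w(D)$, and $t_{wv}E_v(D)=0$ unless both variables of $m_{vw}$ are in $D$. The maps $t_{wv}$ $(v\subset w)$ are the components of an endomorphism $t$ of $L$, whose other components are zero.
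\end{lemma}

\begin{proof}
Let $a'_0$ be the lowest non-zero coefficient of $a'$ as a polynomial in $\zeta$. The Laurent coefficients of $a/a'$ lie in $S_\tau[1/a'_0]$, so $\partial_\zeta E_\sigma(D)\subseteq E_\tau(D)$. If $\zeta\notin D$, then $a'=a'_0$, so $\partial_\zeta(\zeta E_\sigma(D))=0$. Since all these maps are $S$-linear, the first assertion follows.

If $D$ is admissible, then (A1) and (A2) leave only finitely many $w\supset v$ with both variables of $m_{vw}$ in $D$. So each $x\in E_v$ is killed by almost all $t_{wv}$.
\end{proof}

\begin{definition}
For $v\in V$, let $Y_v$ be the $S$-submodule of $K_v\subseteq E_v$ generated by the elements $1/z_{v\cat k}$, $k<\omega$. Put $Y=\bigoplus_vY_v$. Let $R=S\oplus Y$ be the trivial extension of $S$ by $Y$, so $R$ is commutative and $Y^2=0$. Put
$$\PP_v=\pp_v\oplus Y,\qquad \hat E_v=\Hom_S(R,E_v),\qquad M=\bigoplus_{v\in V}\hat E_v.$$
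\end{definition}

We view $M$ as the $R$-module of all $S$-linear maps $\psi\colon R\to L$ with bounded image. Evaluation at $1$ identifies the submodule of $M$ annihilated by $Y$ with $L$. Under this identification, $\psi y=\psi(y)$ for $y\in Y$.

\begin{lemma}\label{ext}
(i) $\hat E_w$ is the injective hull of $R/\PP_w$, and $\card\hat E_w\le\card S$. The ring $R_{\PP_w}$ is noetherian.

(ii) For each $n\ge2$, the rule $\psi\mapsto t^n\psi$ defines an $R$-endomorphism of $M$.
\end{lemma}

\begin{proof}
If $v\not\subseteq w$, then a variable in $\sigma_v\setminus\sigma_w$ kills $Y_v$. So $Y_v$ vanishes at $\pp_w$, and $\Hom_S(Y_v,E_w)=0$. If $v\subseteq w$, then $1\in Y_v$, and at most one $z_{v\cat k}$ belongs to $\sigma_w$. So the localization of $Y_v$ at $\pp_w$ is generated by $1$ and at most one further element.

(i) It follows that $R_{\PP_w}$ is a finite module over $S_{\pp_w}$, and that each $\psi\in\hat E_w$ is determined by finitely many of its values. The coinduced module $\hat E_w$ is injective. Since $Y^2=0$, it is an essential extension of $E_w$, and hence of $R/\PP_w$.

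(ii) Let $\psi\in\hat E_w$. We have to prove that $t^n\psi(R)$ is bounded. Put $Z=\{z_{v\cat k}\mid v\in V,\ v\subseteq w,\ k<\omega\}$. By the first paragraph, $\psi(R)$ is generated by finitely many elements together with elements of the form $x/z$, where $x$ is one of the former and $z\in Z\setminus\sigma_w$. So $\psi(R)\subseteq E_w(D\cup Z)$ for an admissible $D$.

By Lemma \ref{t}, it suffices to show that there are only finitely many chains $w=w_0\subset\dots\subset w_n$ such that all variables of all $m_{w_iw_{i+1}}$ lie in $D\cup Z$. Among these variables, only $z_{c(w_0,w_1)}$ can belong to $Z$. As $n\ge2$, we get $z_{c(w_1,w_2)}\in D$. Since $c(w_1,w_2)\supseteq c(w_0,w_1)$, (A1) leaves finitely many possibilities for $c(w_0,w_1)$. Then (A2) leaves finitely many for $w_1$. By (A1) and (A2), each $w_i$ with $i\ge1$ allows only finitely many $w_{i+1}$.
\end{proof}

Thus $F[t^2,t^3]$ acts on $M$ by $R$-endomorphisms. Consider the matrices
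$$\alpha=\begin{pmatrix}1-t\\t^2\end{pmatrix},\qquad\beta=\begin{pmatrix}(1+t)(1+t^2)&t^2\end{pmatrix}$$
over $F[t]$. We have $\beta\alpha=1$, so
$$e=\alpha\beta=\begin{pmatrix}1-t^4&t^2-t^3\\t^2+t^3+t^4+t^5&t^4\end{pmatrix}$$
is idempotent. Its entries lie in $F[t^2,t^3]$, so $N=e(M^2)$ is a direct summand of the $R$-module $M^2$.

\begin{lemma}\label{g}
Assume that $N$ is a direct sum of indecomposable modules. Then there is an automorphism $g$ of $L$ such that $f=(1-t)g$ has the following property:
\begin{equation}\tag{$**$}
\begin{gathered}
\text{for each $v\in V$ and all but finitely many $k$,}\\
f_{wv}(1/m_{vw})=0\ \text{ for all }w\in V\text{ with }w\supseteq v\cat k.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{known}(i), $N$ is a direct sum of copies of the modules $\hat E_v$. To count them, use the functor $\Hom_R(R/\PP_v,-)_{\PP_v}$, which preserves direct sums. It takes $\hat E_v$ to $K_v$, and all the other $\hat E_w$ to zero. So it takes $t^2$ and $t^3$ to zero, and $N$ to a space of dimension one. Hence there is an isomorphism $u\colon M\to N$.

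The submodule of $N$ annihilated by $Y$ is $e(L^2)$. The map $\alpha\colon L\to e(L^2)$ is an isomorphism with inverse $\beta$. So $u{\restriction}L=\alpha g$ for an automorphism $g$ of $L$. The first coordinate of $u$ is an $R$-endomorphism $u_1$ of $M$ which extends $f=(1-t)g$.

Let $x\in K_v$. Define $\psi\in\hat E_v$ as multiplication by $x$ on $Y_v$, and as zero on $S$ and on the other $Y_w$. For $y\in Y_v$ we have $f(xy)=u_1(\psi y)=(u_1\psi)(y)$. So $f(xY_v)$ is bounded.

Suppose that $(**)$ fails at $v$. Then for infinitely many $k$ there is $w_k\supseteq v\cat k$ with $f_{w_kv}(1/m_{vw_k})\ne0$. The variables $y_{vw_k}$ form an admissible set, which is contained in some $D\in\mathcal D$. Let $\mu\in S$ be the product of all variables in $D\setminus\sigma_v$, and let $x=1/\mu\in K_v$. Then all $1/m_{vw_k}$ belong to $xY_v$. So $f(xY_v)$ is unbounded, a contradiction.
\end{proof}

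\begin{proposition}\label{nog}
There is no automorphism $g$ of $L$ such that $f=(1-t)g$ satisfies $(**)$.
\end{proposition}

The model is the fact that a polynomial in $t$ with a non-zero linear term is not invertible. To obtain a substitute for the degree, we will restrict $g$ to a suitable branch of $T$ and then use Ramsey theory.

Assume that $g$ exists, and put $h=g^{-1}$. By $(*)$, all $g_{vv}$ and $h_{vv}$ are automorphisms.

Given $b\in\omega^\omega$, put $v_n=b{\restriction}2n$ and $z_n=z_{b\restriction(2n+1)}$. We replace each subscript $v_n$ by $n$, so we write $\sigma_n$, $K_n$, $E_n$, $y_{ij}$, $m_{ij}=z_iy_{ij}$, $\varphi_{ji}$, and so on. For a finite set $s=\{i_0<\dots<i_k\}\subseteq\omega$ and $\varphi\in\{g,h\}$, define
$$\xi_s=\frac1{m_{i_0i_1}\cdots m_{i_{k-1}i_k}}\in K_{i_0}\subseteq E_{i_0},\qquad\varphi[s]=\varphi_{i_ki_0}(\xi_s)\in E_{i_k}.$$
For $k=0$, $\xi_s$ is the element $1$ of $E_{i_0}$.

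Let $C_n$ be the set of all elements of $K_n$ of the form $r\varphi[s]$, where $\varphi\in\{g,h\}$, $\max s=n$, and $r$ is a monomial in $\sigma_n$. This set depends only on $v_n$. It is finite, because $\sigma_n$ acts locally nilpotently on $E_n$.

\begin{lemma}\label{branch}
There is $b\in\omega^\omega$ such that for all $n<j<\omega$:

(B1) if $\max s=n$ and $\varphi\in\{g,h\}$, then $\varphi(\xi_s/z_n)$ has zero component in $E_j$;

(B2) $f_{jn}(1/m_{nj})=0$;

(B3) $C_n\subseteq K_j$.
\end{lemma}

\begin{proof}
Suppose that $v_n$ is defined. Write each element of $C_n$ as a fraction over $S_{\sigma_n}$. Let $D_n$ be the admissible set of all variables involved in these fractions, and in those chosen at the earlier stages.

By (A1) and $(**)$, we can choose $b(2n)$ so that $z_n\notin D_n$, and so that (B2) holds for this $n$ however $b$ is continued.

Next, the finitely many elements $\varphi(\xi_s/z_n)$ in (B1) have non-zero components at only finitely many $w\in V$. For all but finitely many values of $b(2n+1)$, none of these $w$ extends $v_{n+1}$. By (A2), for all but finitely many values we also have $y_{i,n+1}\notin D_n$ for all $i\le n$. Choose a value with both properties.

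Then (B1) holds. The set $\sigma_{n+1}\setminus\sigma_n=\{z_n\}\cup\{y_{i,n+1}\mid i\le n\}$ is disjoint from $D_n$ for each $n$. So the fractions chosen for $C_n$ involve no variable from $\sigma_j$, which gives (B3).
\end{proof}

Fix such a $b$. For $\eta=\{\eta_0<\eta_1<\dots\}\in[\omega]^\omega$ and $k\le l$, write $\eta_{k,l}=\{\eta_k,\dots,\eta_l\}$.

\begin{lemma}\label{formula}
Let $\varphi\in\{g,h\}$.

(i) The component of $\varphi(\xi_s)$ in $E_j$ is zero for $j\notin s$. For $j\in s$ it equals $\xi_{s''}\,\varphi[s']$, where $s'=\{i\in s\mid i\le j\}$ and $s''=\{i\in s\mid i\ge j\}$.

(ii) $g[\{i,j\}]\ne0$ for all $i<j$.

(iii) For each $\eta\in[\omega]^\omega$, $\varphi[\eta_{0,k}]=0$ for all but finitely many $k$.
\end{lemma}

\begin{proof}
(i) If $j\in s$, then $\xi_s=\xi_{s''}\xi_{s'}$. The variables of $\xi_{s''}$ are outside $\sigma_j$, so $\xi_{s''}\in K_j$, and we use $K_j$-linearity. If $j<\min s$, use $(*)$. In the remaining case, let $n=\max s'<j$. Then $\xi_s$ is a multiple of $\xi_{s'}/z_n$ by an element of $S_{\pp_j}$, and (B1) applies.

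(ii) Let $s=\{i,j\}$ and $\gamma=g_{ii}(1)$. Then $0\ne\gamma\in C_i$, so $\gamma\in K_j$ by (B3). By (i), the only non-zero component of $g(\xi_s)$ at a proper initial segment of $v_j$ is $\gamma/m_{ij}\in E_i$. So (B2) gives
$$0=f_{ji}(\xi_s)=g[s]-t_{ji}(\gamma/m_{ij})=g[s]-\partial_{ji}(\gamma)=g[s]-\gamma.$$

(iii) The variables $z_{\eta_k}$ and $y_{\eta_k\eta_{k+1}}$, $k<\omega$, form an admissible set, which is contained in some $D\in\mathcal D$. Let $\mu$ be the product of all variables in $D\setminus\sigma_{\eta_0}$. All $\xi_{\eta_{0,k}}$ lie in the cyclic submodule of $E_{\eta_0}$ generated by $1/\mu$. The image of this submodule under $\varphi$ is bounded.
\end{proof}

The elements $h[s]$ need not lie in the fields $K_n$. The next lemma corrects this.

\begin{lemma}\label{socle}
Let $\eta\in[\omega]^\omega$ and $a_k=h[\eta_{0,k}]$. There are $n<\omega$ and monomials $r_k$ in $\sigma_{\eta_k}\setminus\sigma_{\eta_{k-1}}$, $1\le k\le n$, such that
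\begin{itemize}
\item[--] $\gamma_k=r_1\cdots r_ka_k$ belongs to $C_{\eta_k}$ for each $k\le n$;
\item[--] $\gamma_n\ne0$, and $r_1\cdots r_na_k=0$ for all $k>n$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose the $r_k$ by induction, so that the elements $r_1\cdots r_ka_l$ $(l\ge k)$ are annihilated by $\sigma_{\eta_k}$ and are not all zero. This holds for $k=0$, since $a_0\ne0$ and each $\xi_{\eta_{0,l}}$ is annihilated by $\sigma_{\eta_0}$.

If all these elements with $l>k$ are zero, we stop and put $n=k$. Otherwise, let $r_{k+1}$ be a monomial in $\sigma_{\eta_{k+1}}\setminus\sigma_{\eta_k}$ of maximal degree among those that do not annihilate all of them. It exists by local nilpotence and Lemma \ref{formula}(iii). The same lemma shows that the process stops.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nog}]
For $\eta\in[\omega]^\omega$, put
$$\ell(\eta)=\max\{\eta_k\mid g[\eta_{0,k}]\ne0\}.$$
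By Lemma \ref{formula}, $\ell(\eta)$ is defined and $\ell(\eta)\ge\eta_1$. The function $\ell$ is Borel. Write $\eta^{(k)}=\{\eta_k,\eta_{k+1},\dots\}$.

Apply Theorem \ref{sets}(ii) to $\mathcal X=\{\eta\mid\ell(\eta)<\ell(\eta^{(1)})\}$, and denote the resulting set by $\eta$. (The Galvin--Prikry theorem is applied to the shift in a similar way in \cite{KST}.) Since $\ell(\eta^{(k)})>\eta_k$, the sequence $\ell(\eta^{(k)})$ is unbounded. So $[\eta]^\omega$ is not disjoint from $\mathcal X$, and therefore
$$\ell(\eta^{(0)})<\ell(\eta^{(1)})<\ell(\eta^{(2)})<\cdots.$$

Take $n$, $r_k$ and $\gamma_k$ from Lemma \ref{socle}. Let $j=\ell(\eta^{(n)})$, so $j=\eta_l$ for some $l>n$. Put $x=r_1\cdots r_n\,\xi_{\eta_{0,l}}\in E_{\eta_0}$. By Lemma \ref{formula}(i), the component of $hx$ in $E_{\eta_k}$ is
$$r_{k+1}\cdots r_n\,\gamma_k\,\xi_{\eta_{k,l}}\qquad\text{for }k\le n,$$
and the components of $hx$ in all the other $E_i$ are zero. By $(*)$, components outside the branch do not contribute to the component of $ghx$ in $E_j$. By (B3), all $\gamma_k$ lie in $K_j$. So the component of $ghx$ in $E_j$ is
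$$\sum_{k\le n}r_{k+1}\cdots r_n\,\gamma_k\,g[\eta_{k,l}].$$
The terms with $k<n$ vanish, because $\eta_l>\ell(\eta^{(k)})$. The remaining term $\gamma_n\,g[\eta_{n,l}]$ is non-zero. But $ghx=x\in E_{\eta_0}$ and $j>\eta_0$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be a field. There are a commutative local $F$-algebra $R$ and a countable family $(\PP_v)$ of prime ideals of $R$ such that each $R_{\PP_v}$ is noetherian, and $\bigoplus_v E(R/\PP_v)^2$ has a direct summand which is not a direct sum of indecomposable modules. The ring $R$ and the modules $E(R/\PP_v)$ have cardinality at most $\max(\dd,\card F)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{ext} and \ref{g} and Proposition \ref{nog}, the ring $R=S\oplus Y$ has all these properties except that of being local. The span of $Y$ and of all monomials other than $1$ is a maximal ideal $\mathfrak m$ containing every $\PP_v$. So the $\hat E_v$ are modules over $R_{\mathfrak m}$, and they are the injective hulls of the modules $R_{\mathfrak m}/\PP_vR_{\mathfrak m}$. The $R$-linear and $R_{\mathfrak m}$-linear endomorphisms of $M^2$ coincide. Hence we can replace $R$ by $R_{\mathfrak m}$.
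\end{proof}

\section{Summands of sums of modules with few generators}

In this section the ring is arbitrary. The classical proof of $\AZ(\aleph_0)$ splits off a finite direct sum at each of countably many steps, so it can treat only countably many summands. Instead, we will approximate an automorphism of the whole module by elements of a countable group.

Let $M=\bigoplus_{i\in I}M_i$ be an Azumaya module with $I\subseteq2^\omega$. Let $p=\pi_P$ for some $P\subseteq I$, and let $e\in\End(M)$ be an idempotent with $e\equiv p$. For $f\in\End(M)$, denote by $f^\Delta$ the diagonal endomorphism with the components $f_{ii}$.

Let $\mathcal B$ be the countable algebra of traces on $I$ of clopen subsets of $2^\omega$. Choose a countable subring $\Lambda\subseteq\End(M)$ which contains $e$, $p$ and all $\pi_C$ $(C\in\mathcal B)$, is closed under $f\mapsto f^\Delta$, and contains the inverse of each automorphism belonging to it. Let $\mathcal G$ be the group of all automorphisms $U\in\Lambda$ with $U\equiv1$.

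For $f\in J$, the map $1+f$ need not be invertible. However, it agrees with a member of $\mathcal G$ on any finite set:

\begin{lemma}\label{approx}
Let $f\in\Lambda\cap J$, and let $Q$ be a finite subset of $M$. There is $W\in\mathcal G$ such that $Wx=x+fx$ for all $x\in Q$, and $Wy=y$ for all homogeneous $y$ with $fy=0$.
\end{lemma}

\begin{proof}
We use induction on the size of the union $A$ of the supports of the elements $fx$, $x\in Q$. If $A=\emptyset$, take $W=1$.

Otherwise, fix $i\in A$. Let $B$ be the union of the supports of $x$, $fx$ and $f\pi_ix$ for $x\in Q$. Choose $C\in\mathcal B$ with $C\cap B=\{i\}$, and put
$$W_1=1+\pi_Cf^\Delta+\pi_Cf(1-\pi_C).$$
Each $1+f_{kk}$ is a unit of the local ring $\End(M_k)$. So $W_1$ is triangular with respect to $M=M_C\oplus M_{I\setminus C}$, with invertible diagonal blocks. Hence $W_1\in\mathcal G$. It fixes each homogeneous $y$ with $fy=0$. For $x\in Q$ we have
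$$W_1x=x+\pi_if\pi_ix+\pi_if(x-\pi_ix)=x+\pi_Cfx.$$

Put $f_1=(1-\pi_C)fW_1^{-1}\in\Lambda\cap J$. For $x\in Q$, the element $f_1W_1x=(1-\pi_C)fx$ has support in $A\setminus\{i\}$. Moreover, $f_1$ kills each homogeneous element killed by $f$. The inductive hypothesis for $f_1$ and $W_1Q$ gives $W_2\in\mathcal G$, and $W=W_2W_1$ is as required.
\end{proof}

For $U\in\mathcal G$, put $e_U=UeU^{-1}$, so $e_U\equiv p$. Define
$$Z(U)=\bigoplus_{i\in I}\bigl(M_i\cap\Ker(e_U-p)\bigr).$$
Write $U'\le U$ if $U'U^{-1}$ is the identity on $Z(U)$. For a homogeneous $y$ we have $py\in\{0,y\}$. So $Z(U)$ is invariant under $p$, and $U'\le U$ implies $Z(U)\subseteq Z(U')$. It follows that $\le$ is a preorder on $\mathcal G$.

\begin{lemma}\label{dense}
For each homogeneous $x\in M$, the set
$$\mathcal G_x=\{U\in\mathcal G\mid x\in Z(U)\text{ and }Ux\in Z(U)\}$$
is dense in $(\mathcal G,\le)$.
\end{lemma}

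\begin{proof}
Let $U\in\mathcal G$. Put $f=(2p-1)(e_U-p)\in\Lambda\cap J$. Then
$$1+f=pe_U+(1-p)(1-e_U),\qquad\text{so}\qquad(1+f)e_U=p(1+f).$$
Take $W$ from Lemma \ref{approx} for $f$ and $Q=\{Ux,e_UUx\}$. As $f$ kills $Z(U)$, we have $U_1=WU\le U$. Put $e_1=e_{U_1}$ and $y=U_1x=(1+f)Ux$. Then
$$e_1y=We_UUx=(1+f)e_UUx=py.$$

Next, put $f'=(e_1-p)(2p-1)\in\Lambda\cap J$. Then
$$1+f'=e_1p+(1-e_1)(1-p),\qquad\text{so}\qquad e_1(1+f')=(1+f')p.$$
The kernel of $e_1-p$ is invariant under $p$: if $e_1z=pz$, then $e_1pz=e_1^2z=pz$. So $f'$ kills both $y$ and $Z(U_1)$.

Take $W'$ from Lemma \ref{approx} for $f'$ and the set $Q'$ consisting of $x$, $y$ and the homogeneous components of $y$. Then $U_2=W'^{-1}U_1\le U_1$, and $U_2x=W'^{-1}y=y$. For each homogeneous $z\in Q'$ we have $pz\in\{0,z\}$, and therefore
$$e_{U_2}z=W'^{-1}e_1(1+f')z=W'^{-1}(1+f')pz=pz.$$
So $x$ and $y$ belong to $Z(U_2)$, and $U_2\in\mathcal G_x$.
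\end{proof}

\begin{theorem}\label{positive}
$\AZ(\kappa)$ holds for every infinite cardinal $\kappa<\covM$.
\end{theorem}

\begin{proof}
Let $N$ be a summand of an Azumaya module $M=\bigoplus_{i\in I}M_i$ with all $M_i$ $\kappa$-generated. By Theorem \ref{known}(ii), we may assume that $N$ is $\kappa$-generated. Then $N$ lies in a subsum with at most $\kappa$ terms, so we may assume that $\card I\le\kappa$.

By Lemma \ref{normal}, after enlarging $M$ we may also assume that $N=eM$, where $e^2=e\equiv p=\pi_P$. Since $\kappa<2^{\aleph_0}$, we can identify $I$ with a subset of $2^\omega$. So we are in the setting above.

Let $H$ be a set of at most $\kappa$ homogeneous generators of $M$. By Lemma \ref{dense} and Theorem \ref{sets}(i), there is a downward directed $\mathcal F\subseteq\mathcal G$ which meets $\mathcal G_x$ for all $x\in H$.

If $Ux\in Z(U)$ and $U'\le U$, then $U'x=Ux\in Z(U')$. So the elements $x$ such that $Ux\in Z(U)$ for some $U\in\mathcal F$ form a submodule. It contains $H$, hence it equals $M$. For any such $U$, put $\theta x=Ux$. Since $\mathcal F$ is directed, $\theta$ is a well-defined endomorphism of $M$. It is injective, because each $U$ is.

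The directed union of the submodules $Z(U)$, $U\in\mathcal F$, also contains $H$, so it equals $M$. If $y\in Z(U)$ with $U\in\mathcal F$, then $y=\theta(U^{-1}y)$. So $\theta$ is an automorphism.

Finally, if $U\in\mathcal F$ and $Ux\in Z(U)$, then $Uex=e_UUx=pUx\in Z(U)$. So $\theta e=p\theta$. Therefore $N\cong M_P$ is an Azumaya module.
\end{proof}

For countable sums, the classical exchange argument can be pushed as far as Theorem \ref{main} allows:

\begin{proposition}\label{countable}
Let $\aleph_0\le\kappa<\dd$, and let $M=\bigoplus_{n<\omega}M_n$ be an Azumaya module with all $M_n$ $\kappa$-generated. Then each summand $N$ of $M$ is an Azumaya module.
\end{proposition}

\begin{proof}
Put $B_n=M_0\oplus\dots\oplus M_n$. If $M=L\oplus L'$, then Theorem \ref{known}(iii) gives $M=B_n\oplus L_1\oplus L_1'$ with $L_1\subseteq L$ and $L_1'\subseteq L'$. So $L=A\oplus L_1$, where $A=L\cap(B_n\oplus L'_1)$. The module $A$ contains $L\cap B_n$. It is isomorphic to a summand of $B_n$, so it is an Azumaya module.

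Starting from $N_\emptyset=N$, we use this to choose decompositions $N_s=A_{s\cat n}\oplus N_{s\cat n}$ for all $s\in\omega^{<\omega}$ and $n<\omega$, such that $A_{s\cat n}$ is an Azumaya module containing $N_s\cap B_n$.

For $x\in N$, let $x_s\in N_s$ be obtained from $x$ by the successive projections. If $x_s\in B_n$, then $x_{s\cat n}=0$. So $\{s\mid x_s\ne0\}$ is a finitely branching tree. Its infinite branches are pointwise below a single function $h_x\in\omega^\omega$.

Let $H$ be a set of at most $\kappa$ generators of $N$. Since $\kappa<\dd$, some $b\in\omega^\omega$ is not pointwise below any $h_x$, $x\in H$. Then for each $x\in H$ there is $k$ with $x_{b\restriction k}=0$. Hence $N=\bigoplus_{k\ge1}A_{b\restriction k}$.
\end{proof}

\section{Independence, and sums of points of the Ziegler spectrum}

Denote by $\mathfrak k$ the least infinite cardinal $\kappa$ for which $\AZ(\kappa)$ fails.

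\begin{corollary}
(i) $\covM\le\mathfrak k\le\dd$. In particular, Martin's axiom implies $\mathfrak k=2^{\aleph_0}$.

(ii) Let $\kappa$ be an infinite cardinal. The restriction of $\AZ(\kappa)$ to countable direct sums holds if and only if $\kappa<\dd$. The same is true of its further restriction to injective summands $M_i$ over commutative rings.
\end{corollary}

\begin{proof}
Use Theorem \ref{main} with a countable field $F$, together with Theorem \ref{positive} and Proposition \ref{countable}.
\end{proof}

\begin{corollary}
If ZFC is consistent, then each of the following is independent of ZFC:

(i) $\AZ(\aleph_1)$;

(ii) over each commutative ring, every direct summand of a direct sum of $\aleph_1$-generated indecomposable injective modules is a direct sum of indecomposable injective modules.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, both fail when $\dd=\aleph_1$, for example under CH. By Theorems \ref{positive} and \ref{known}(i), both hold when $\covM>\aleph_1$, for example under $\mathrm{MA}+\neg\mathrm{CH}$.
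\end{proof}

Recall that the points of the Ziegler spectrum $\operatorname{Zg}(R)$ are the isomorphism classes of indecomposable pure-injective modules. The complexity found in \cite[\S4]{ST} is located in individual points. In our example each point is an artinian module over a commutative noetherian local ring, and the complexity appears only in their sum:

\begin{corollary}
There is a commutative local ring $R$ such that the class of all direct sums of points of $\operatorname{Zg}(R)$ is not closed under direct summands. Moreover, some countable direct sum of points of $\operatorname{Zg}(R)$ has two decompositions without isomorphic refinements.
\end{corollary}

\begin{proof}
Take $R$, $M$ and $N$ from Section 2. The decomposition of $M^2$ into the modules $\hat E_v$ has no proper refinement. By Theorem \ref{main}, no refinement of $M^2=N\oplus(1-e)M^2$ consists of indecomposable modules.
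\end{proof}

For uncountable index sets, we do not know the exact position of $\mathfrak k$ when $\covM<\dd$. We also do not know whether the ring in Theorem \ref{main} can be a domain, or whether all the indecomposable summands in a counterexample can be isomorphic.

\end{document}
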